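\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prob}[thm]{Problem}

\title{Linear forms permuting an abelian group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a finite abelian group $G$ matchable for integer linear forms $L_1,\ldots,L_k$ in $d$ variables if some subset of $G^d$ is mapped bijectively onto $G$ by every $L_i$. We show that a group of large exponent is matchable if and only if the integral relaxation of this problem is solvable. This answers a question of M\"uyesser for these systems and groups, and the exponent cannot be replaced by the order. We also extend the Bowtell--Keevash count of toroidal queens to any fixed set of directions. The proof adapts the polynomial absorption mechanism of Keevash and Lim.
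\end{abstract}

\section{Introduction}

Let $L=(L_1,\ldots,L_k)$ be a system of integer linear forms in $d$ variables. We say that a finite abelian group $G$ is \emph{$L$-matchable} if there is a set $T\subseteq G^d$ that every $L_i$ maps bijectively onto $G$.

M\"uyesser~\cite[concluding remarks]{Mu} asked for a characterisation of the linear systems and abelian groups for which such a set exists. He describes a system by an integer matrix $A$ with $k$ columns, and seeks $|G|$ solutions of $Ay=0$ in $G^k$ that list all of $G$ in each coordinate. If the non-zero invariant factors of $A$ are all $1$, for example if $A=(A'\mid -\mathrm{Id})$, then the solutions are parametrised by linear forms, and the question is the following.

\begin{prob}\label{prob:main}
Given integer linear forms $L_1,\ldots,L_k$, which finite abelian groups are $L$-matchable?
\end{prob}

For example, for the forms
\[ x,\quad y,\quad x+y \]
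we are asking for a transversal in the addition table of $G$. Paige~\cite{Pa} showed that one exists unless the Sylow $2$-subgroup is non-trivial and cyclic. If we add a fourth form,
\[ x,\quad y,\quad x+y,\quad x-y, \]
then for $G=\ZZ_n$ we get the toroidal $n$-queens problem. P\'olya~\cite{Po} proved that it is solvable exactly when $\gcd(n,6)=1$, and Evans~\cite{Ev} dealt with all finite abelian groups.

In both examples, non-existence is proved by summing an identity over $T$, and such a proof also excludes solutions with integer weights. Call $G$ \emph{$L$-divisible} if there is $\phi:G^d\to\ZZ$ whose sum over $L_i^{-1}(g)$ is $1$ for all $i$ and all $g\in G$. This can be tested by integer linear algebra. By duality, it fails exactly when there are $f_1,\ldots,f_k:G\to\RR/\ZZ$ with
\[ \sum_i f_i(L_i(y))=0\ \text{ for all }y\in G^d,\qquad\text{but}\qquad \sum_i\sum_{g\in G}f_i(g)\neq0. \]
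Our main result is that there is no other obstruction.

\begin{thm}\label{thm:main}
For every system $L$ of integer linear forms there is $C$ such that a finite abelian group of exponent at least $C$ is $L$-matchable if and only if it is $L$-divisible.
\end{thm}

The theorem becomes false if ``exponent'' is replaced by ``order'' (see Section~\ref{sec:conclude}). As in Paige's theorem, divisibility depends only on a few Sylow subgroups of low rank. A form is \emph{primitive} if its coefficients have greatest common divisor $1$.

\begin{prop}\label{prop:sylow}
Let $L_1,\ldots,L_k$ be primitive. There is $r_0\geq k$ such that a finite abelian group is $L$-divisible if and only if each of its Sylow $p$-subgroups with $p\leq k$ and rank less than $r_0$ is $L$-divisible.
\end{prop}

We deduce Theorem~\ref{thm:main} from a more general statement that also counts solutions. A \emph{common transversal} of subgroups $K_1,\ldots,K_k$ is a set that meets every coset of every $K_i$ exactly once.

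\begin{thm}\label{thm:sub}
For every $k\geq2$ there is $c>0$ such that the following holds as $n\to\infty$. Let $K_1,\ldots,K_k$ be subgroups of index $n$ in a finite abelian group $X$, with $|X:K_i+K_j|\leq n^c$ for all $i\neq j$. Suppose that some $\phi:X\to\ZZ$ has sum $1$ on every coset of every $K_i$. Then the number of common transversals is
\[ \left((1+o(1))\frac{|X|}{n\,\ee^{k-1}}\right)^n. \]
In particular, a common transversal exists when $n$ is large.
\end{thm}

This also applies to matrices with arbitrary invariant factors. Call $A$ \emph{non-degenerate} if any two coordinates are linearly independent as functions on its rational kernel.

\begin{cor}\label{cor:matrix}
Fix a non-degenerate integer matrix $A$ and an integer $r$. For all sufficiently large abelian groups of rank at most $r$, and in particular for all large cyclic groups, M\"uyesser's problem for $A$ has a solution if and only if it has a solution with integer weights.
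\end{cor}

For two variables and cyclic groups the answer is fully explicit.

\begin{cor}\label{cor:queens}
Fix pairwise non-parallel primitive vectors $v_1,\ldots,v_k\in\ZZ^2$ with $k\geq2$. Let $Q(n)$ count the ways to place $n$ pieces on $\ZZ_n^2$ with no two on a line in any direction $v_i$. If for some prime $p\mid n$ the $v_i$ represent all $p+1$ directions of $\FF_p^2$, then $Q(n)=0$. For all other $n$,
\[ Q(n)=\left((1+o(1))\,n/\ee^{k-1}\right)^n. \]
\end{cor}

For the first example above, Eberhard, Manners and Mrazovi\'c~\cite{EMM} proved a much more precise count, and M\"uyesser and Pokrovskiy~\cite{MP} proved a robust existence theorem in all large groups. For queens, the lower bound in Corollary~\ref{cor:queens} is the theorem of Bowtell and Keevash~\cite{BK}. We know of no earlier lower bound of this strength for five or more directions. The upper bounds in all our counts are due to Luria~\cite{Lu}. Algebraic criteria for common transversals and simultaneous complete mappings can be found in~\cite{ALM,Lo}; the general ones require the prime divisors of the group order to be large compared with the number of constraints.

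\section{Overview of the proof}

Most of the work is in Theorem~\ref{thm:sub}, so we begin by rephrasing it. Factoring out $K=\bigcap_iK_i$ divides both the number of common transversals and the claimed formula by $|K|^n$. Hence we may assume $K=0$, and so $|X|\leq n^k$.

Let $\pi_i:X\to V_i=X/K_i$ be the quotient map. Let $\cH$ be the $k$-uniform hypergraph on the disjoint union $V$ of the $V_i$, in which each $a\in X$ gives an edge $\{\pi_1(a),\ldots,\pi_k(a)\}$. It is regular of degree $D=|X|/n$, and its perfect matchings are the common transversals.

We write $\ZZ[U]$ for the group ring of an abelian group $U$, with monomials $x^a$ for $a\in U$. The maps $\pi_i$ combine to a linear map
\[ \partial:\ZZ[X]\to\ZZ^V=\bigoplus_i\ZZ[V_i], \]
which sends $x^a$ to the indicator of the edge $a$. Let $\Lambda$ be its image. A set $S\subseteq V$ is \emph{divisible} if $1_S\in\Lambda$. The hypothesis of Theorem~\ref{thm:sub} says that $V$ is divisible.

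The proof has five steps.
\begin{enumerate}
\item \textbf{Small signed solutions.} We show that every $f\in\Lambda$ equals $\partial\phi$ for some $\phi$ that is not much larger than $f$.
\item \textbf{Absorption.} Given a sparse set $R$, we find one short list of signed edges from which every divisible subset of $R$ can be assembled. Gadgets then convert this list into a set $B$ such that $B\cup S$ has a perfect matching for every divisible $S\subseteq R$.
\item \textbf{Almost-perfect matching.} We find many matchings that cover nearly all of $V\setminus(R\cup B)$.
\item \textbf{Cover down.} We extend each of them so that, apart from $B$, only vertices of $R$ are left uncovered. These are absorbed by $B$, which proves Theorem~\ref{thm:sub}.
\item \textbf{From subgroups to forms.} A group of large exponent need not satisfy the index condition. We split off a factor that has an algebraic solution, and show that the other factor is divisible and satisfies the condition.
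\end{enumerate}

\subsection{Polynomial decompositions}

Steps 1 and 2 rest on the idea that Keevash and Lim~\cite{KL1} used to construct a common figure for dominoes. They encode configurations by polynomials, write a small divisible error as a short sum of products of binomials, and lift each product to a signed cube that affects just one direction. They then use cubes with freely chosen sides to pass from signed solutions to true ones.

For $a_1,\ldots,a_j\in U$ we write
\[ [a_1,\ldots,a_j]=(1-x^{a_1})\cdots(1-x^{a_j}), \]
and call $\pm x^a[a_1,\ldots,a_j]$ a \emph{basic polynomial of order $j$}. Let $I=I(U)$ be the ideal of polynomials with coefficient sum zero. Then $I^j$ is additively generated by the basic polynomials of order $j$. The \emph{size} $|F|$ of a polynomial or vector is the sum of the absolute values of its coefficients.

The decomposition theorem of Keevash and Lim~\cite{KL2} concerns $\ZZ[x]$ with a bound on the degree. We need a version for all finite abelian groups, which we prove directly. The proof is more elementary than theirs, since there is no degree to control.

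\begin{thm}\label{thm:decomp}
Fix $m\geq1$ and let $n$ be large. If $U$ is an abelian group of order at most $n$, then every $F\in I(U)^m$ is a sum of at most $|F|(\log n)^{O(1)}$ basic polynomials of order $m$.
\end{thm}

Several other ingredients are adapted from earlier work. The scheme of reserve, absorber, almost-perfect matching and cover follows Delcourt and Postle~\cite{DP} and Keevash~\cite{K24}, and its use for counting follows~\cite{K18}. Routing an absorber through a sparse auxiliary graph goes back to Montgomery~\cite{Mo}. Lemma~\ref{lem:weights} is a form of the regularity boosting of~\cite{GKLO}, and Lemma~\ref{lem:greedy} is a standard random greedy analysis, as in~\cite{BB}.

\subsection{Organisation of the paper and notation}

Sections~\ref{sec:signed} to~\ref{sec:forms} carry out the five steps in order. Section~\ref{sec:conclude} discusses the limits of the results.

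In Sections~\ref{sec:signed} to~\ref{sec:cover} we work in the setting of Theorem~\ref{thm:sub}. We put $\gamma=1/(40k)$ and $\eps=\gamma/(2k)$, take $c$ sufficiently small in terms of $k$ and $\eps$, and then take $n$ large. Implicit constants do not depend on $c$, $n$ or $X$. A quantity is \emph{tiny} if it is at most $n^{O(c)}$; this includes fixed powers of $\log n$. A set is \emph{small} if it has $O(n^{1-\eps/2})$ elements.

For $j\neq i$ we have $|\pi_j(K_i)|\geq n^{1-c}$. So if $y$ is a uniformly random edge through $v\in V_i$, then
\begin{equation}\label{eq:spread}
\mathbb{P}(\pi_j(y)=u)\leq n^{c-1}\qquad\text{for all }j\neq i\text{ and }u\in V_j.
\end{equation}
In particular, given a small set, almost every edge through $v$ avoids it, except possibly at $v$.

\section{Small signed solutions}\label{sec:signed}

Here we carry out Step 1. We first prove Theorem~\ref{thm:decomp}, and then transfer it to $\cH$.

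\subsection{Decomposition in a finite group}

Brackets are symmetric in their entries, and satisfy
\begin{align}
[a_1,\ldots,a_j]-x^a[a_1,\ldots,a_j]&=[a,a_1,\ldots,a_j],\label{eq:shift}\\
[a,a_2,\ldots,a_j]+[a',a_2,\ldots,a_j]-[a+a',a_2,\ldots,a_j]&=[a,a',a_2,\ldots,a_j].\label{eq:add}
\end{align}

\begin{lem}[Compression]\label{lem:compress}
Let $U$ be a finite abelian group with generators $g_1,\ldots,g_r$, where $r\geq1$. Let $K\leq U$, and let $J$ be the ideal generated by the $[a]$ with $a\in K$. Then every element of $J$ is congruent modulo $I^m$ to an element of $J$ of size at most $(2r)^m$. Moreover, $|I/I^m|\leq|U|^{mr^m}$.
\end{lem}

\begin{proof}
The ideal $JI^{j-1}$ is additively generated by the $x^a[a_1,\ldots,a_j]$ with $a_1\in K$. Modulo $JI^j$, the factor $x^a$ can be dropped by \eqref{eq:shift}, and the bracket is additive in each entry by \eqref{eq:add}. We can therefore expand $a_2,\ldots,a_j$ in the generators and move all integer coefficients into the first entry. So every element of $JI^{j-1}$ is congruent modulo $JI^j$ to a sum
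\[ \sum_{s\in[r]^{j-1}}[b_s,g_{s_1},\ldots,g_{s_{j-1}}]\qquad\text{with }b_s\in K. \]
Apply this for $j=1,\ldots,m-1$ in turn, and note that $JI^{m-1}\subseteq I^m$. The total size is at most $\sum_{j<m}2^jr^{j-1}\leq(2r)^m$. For the last claim, take $K=U$ and count the choices of the $b_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Assume $F\neq0$, and choose $r\leq\log_2n$ generators of $U$. For $1\leq j\leq m$ let $N_j=|U|(m!)^{m-j}$ and $U_j=(\ZZ/N_j\ZZ)^r$, with standard generators $g_1,\ldots,g_r$. There are natural surjections $U_1\to\cdots\to U_m\to U$.

Lift $F$ term by term to $\tilde F\in\ZZ[U_1]$. The ideal $I(U_1)^m$ maps onto $I(U)^m$, so $\tilde F\in I(U_1)^m+J$, where $J$ is the kernel of $\ZZ[U_1]\to\ZZ[U]$. Apply Lemma~\ref{lem:compress} with $K=\ker(U_1\to U)$. We obtain $F_1\in I(U_1)^m$ that maps to $F$ and has $|F_1|\leq|F|+(2r)^m$.

Let $F_j$ be the image of $F_1$ in $\ZZ[U_j]$. We show by induction that $F_j$ is a sum of at most $|F|(\log n)^{O(1)}$ basic polynomials of order $j$. The case $j=m$ implies the theorem. For $j=1$, pair the positive and negative terms of $F_1$.

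Suppose that $F_j$ has such a decomposition, with $j<m$. By a \emph{move} we mean adding a basic polynomial of order $j+1$. Consider a summand $\pm x^a[a_1,\ldots,a_j]$. One move removes $x^a$, by \eqref{eq:shift}. Each $a_l$ is a sum of $O(r\log n)$ elements $2^bg_s$ with $2^b<N_j$. So by \eqref{eq:add}, $(\log n)^{O(1)}$ moves turn the bracket into a sum of $(\log n)^{O(1)}$ brackets
\[ [2^{b_1}g_{s_1},\ldots,2^{b_j}g_{s_j}]\qquad\text{with }s_1\leq\cdots\leq s_j. \]
Two moves turn $[a,2a',\ldots]$ first into $2[a,a',\ldots]$ and then into $[2a,a',\ldots]$. Hence $O(\log n)$ moves per bracket shift all the powers of two into the first entry. Finally, one move merges two signed brackets with the same index sequence $s$. Altogether, $|F|(\log n)^{O(1)}$ moves turn $F_j$ into
\[ F'=\sum_{s_1\leq\cdots\leq s_j}[h_sg_{s_1},g_{s_2},\ldots,g_{s_j}]\qquad\text{with }h_s\in\ZZ. \]
Since $F_j\in I(U_j)^{j+1}$, we also have $F'\in I(U_j)^{j+1}$.

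For $1\leq t\leq m$, the number $\binom{N_j}{t}=\frac{N_j}{t}\binom{N_j-1}{t-1}$ is divisible by $N_{j+1}$. So $x^{g_s}\mapsto1-y_s$ defines a ring homomorphism
\[ \ZZ[U_j]\to(\ZZ/N_{j+1}\ZZ)[y_1,\ldots,y_r]/(y_1,\ldots,y_r)^{j+1}. \]
It kills $I(U_j)^{j+1}$, and it sends $F'$ to $\sum_sh_sy_{s_1}\cdots y_{s_j}$. Thus $N_{j+1}$ divides every $h_s$, and $F'$ maps to zero in $\ZZ[U_{j+1}]$. The images of the moves, with signs reversed, are the required decomposition of $F_{j+1}$.
\end{proof}

\subsection{Lifting to the hypergraph}

A \emph{cube} is a polynomial $x^a[a_1,\ldots,a_k]\in\ZZ[X]$ with $a_i\in K_i$ for all $i$. Since $\pi_i$ kills $[a_i]$, every cube lies in the kernel of $\partial$. We extend $\partial$ to real coefficients.

\begin{lem}[Averaging]\label{lem:average}
For every $\phi\in\RR[X]$ there is $\phi^*\in\RR[X]$ such that $\phi-\phi^*$ is a real combination of cubes, and
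\[ |\phi^*|\leq2^k|\partial\phi|,\qquad\|\phi^*\|_\infty\leq2^k\|\partial\phi\|_\infty/D. \]
\end{lem}

\begin{proof}
Let $\mu_i=D^{-1}\sum_{a\in K_i}x^a$ and $\phi^*=\phi-\phi\prod_i(1-\mu_i)$. As $1-\mu_i$ is the average of $[a]$ over $a\in K_i$, the difference $\phi-\phi^*$ is a combination of cubes. Expanding the product writes $\phi^*$ as a signed sum of fewer than $2^k$ terms $\phi\prod_{i\in P}\mu_i$ with $P\neq\emptyset$. The coefficient of $x^a$ in $\phi\mu_i$ is $(\partial\phi)(\pi_i(a))/D$, and multiplying by further factors $\mu_j$ increases neither norm.
\end{proof}

\begin{lem}[Small signed solutions]\label{lem:fill}
There is a tiny $\tau$ such that the following hold.
\begin{enumerate}
\item Every $f\in\Lambda$ equals $\partial\phi$ for some $\phi\in\ZZ[X]$ with $|\phi|\leq\tau|f|$.
\item For $t\geq1$, the vectors in $\ZZ^V$ of size at most $t$ meet at most $(2t+1)^\tau$ cosets of $\Lambda$.
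\end{enumerate}
\end{lem}

\begin{proof}
Let $m=k-1$, $U_i=\bigcap_{j\neq i}\pi_i(K_j)$ and $X_0=\bigcap_i\pi_i^{-1}(U_i)$. The indices $|V_i:U_i|$ and $|X:X_0|$ are at most $n^{k^2c}$, so they are tiny. Let $\Lambda_0$ consist of the $f\in\ZZ^V$ whose restriction to each coset $v+U_i$ lies in $x^vI(U_i)^m$.

Consider $x^v[u_1,\ldots,u_m]$ with $v\in V_i$ and $u_l\in U_i$. Choose $a\in X$ with $\pi_i(a)=v$, and choose $a_j\in K_j$ for $j\neq i$ whose images in $V_i$ are $u_1,\ldots,u_m$. Then $\partial(x^a\prod_{j\neq i}[a_j])$ equals $x^v[u_1,\ldots,u_m]$ on $V_i$ and is zero elsewhere. Applying Theorem~\ref{thm:decomp} on each coset, we conclude that
\begin{equation}\label{eq:lambda0}
\text{every }f\in\Lambda_0\text{ equals }\partial\phi\text{ for some }\phi\in\ZZ[X]\text{ with }|\phi|\leq|f|(\log n)^{O(1)}.
\end{equation}

On a coset $v+U_i$, a vector of size at most $t$ has the form $x^v(\lambda+F)$ with $|\lambda|\leq t$ and $F\in I(U_i)$. Its class modulo $\Lambda_0$ is determined by the integers $\lambda$ and the classes of the $F$ modulo $I(U_i)^m$. The number of cosets is tiny and $\Lambda_0\subseteq\Lambda$, so Lemma~\ref{lem:compress} gives (2).

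For (1), let $0\neq f=\partial\phi$ with $\phi\in\ZZ[X]$ arbitrary. We use a bar for images in $\RR[X/X_0]$. Choose cubes $Q_1,\ldots,Q_s$ whose images form a basis for the span of the images of all cubes, so that $s\leq|X:X_0|$. By Lemma~\ref{lem:average}, $\overline{\phi}-\overline{\phi^*}=\sum_l\lambda_l\overline{Q_l}$ for some real $\lambda_l$. Put $\phi_1=\phi-\sum_l\lfloor\lambda_l\rfloor Q_l$. Then $\partial\phi_1=f$ and
\[ |\overline{\phi_1}|\leq2^k|f|+2^k|X:X_0|. \]
On each coset $a+X_0$, write $\phi_1$ as $x^a(\lambda+F)$ with $F\in I(X_0)$. Use Lemma~\ref{lem:compress} to replace $F$ by a polynomial of size $(\log n)^{O(1)}$ that is congruent to it modulo $I(X_0)^m$. The result $\phi_2$ has size at most $n^{O(c)}|f|$. Since $\pi_i(X_0)\subseteq U_i$, the vector $f-\partial\phi_2=\partial(\phi_1-\phi_2)$ lies in $\Lambda_0$. Its size is at most $|f|+k|\phi_2|$, so \eqref{eq:lambda0} completes the proof.
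\end{proof}

\section{From divisibility to absorption}\label{sec:absorb}

We turn to Step 2. There are three tasks: to choose signed solutions for all divisible subsets of $R$ from one list, to turn a bounded signed solution into two matchings, and to handle vertices that occur many times in the list.

\subsection{One list for all leftovers}

A family of elements of an abelian group is \emph{dissociated} if its subset sums are distinct. Every element of a finite family is a $\{0,\pm1\}$-combination of any maximal dissociated subfamily.

\begin{lem}\label{lem:list}
For every $R\subseteq V$ there are edges $e_1,\ldots,e_M$ and signs $\sigma_1,\ldots,\sigma_M$, with $M\leq n^{O(c)}|R|$, such that for every divisible $S\subseteq R$ there is $N\subseteq[M]$ with
\[ 1_S+\sum_{t\in N}\sigma_t1_{e_t}=0. \]
\end{lem}

\begin{proof}
Let $W\subseteq V$ be maximal such that the vectors $1_w$ with $w\in W$ are dissociated in $\ZZ^V/\Lambda$. Lemma~\ref{lem:fill}(2) gives $2^{|W|}\leq(2kn+1)^\tau$, so $|W|$ is tiny. For each $u\in R$ choose $h_u\in\{0,\pm1\}^W$ with $1_u-h_u\in\Lambda$. By Lemma~\ref{lem:fill}(1), $1_u-h_u=\partial\phi_u$ with $|\phi_u|$ tiny.

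For divisible $S\subseteq R$, the vector $h_S=\sum_{u\in S}h_u$ lies in $\Lambda\cap[-|R|,|R|]^W$. Let $\cD$ be a maximal dissociated set of such vectors in $\ZZ^W$. Then
\[ 2^{|\cD|}\leq(2|\cD||R|+1)^{|W|}, \]
so $|\cD|=O(|W|\log n)$ is tiny. Write each $h\in\cD$ as $\partial\psi_h$ with $|\psi_h|\leq\tau|R||W|$. For every divisible $S\subseteq R$ we now have
\[ 1_S=\sum_{u\in S}\partial\phi_u+\sum_{h\in\cD}\eta_h\,\partial\psi_h\qquad\text{for some }\eta_h\in\{0,\pm1\}. \]
So it suffices to list, with multiplicity, the signed monomials of all the $-\phi_u$, $\psi_h$ and $-\psi_h$.
\end{proof}

\subsection{The cube gadget}

\begin{lem}[Absorbing one set]\label{lem:gadget}
Let $E\subseteq V$ be small, and let $1_S=\partial\phi$ with $\phi\in\ZZ[X]$ and $|\phi|=O(1)$. Then there is a set $B$ of size $O(1)$, disjoint from $E\cup S$, such that $B$ and $B\cup S$ both have perfect matchings.
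\end{lem}

\begin{proof}
Write $\phi=\sum_t\sigma_tx^{e_t}$ with $\sigma_t=\pm1$, and call the indices $t$ \emph{nodes}. For each $v\in V_i$, divide the nodes with $\pi_i(e_t)=v$ into pairs of opposite sign, with one positive node left over exactly when $v\in S$. Call these pairs and singletons the \emph{links} of colour $i$ at $v$. Each node $t$ lies in exactly one link $\omega(t,i)$ of each colour $i$.

We may assume that two nodes share at most one link. To arrange this, replace each $t$ by nodes $(t,P)$ for $\emptyset\neq P\subseteq[k]$, each with edge $e_t$ and with sign $(-1)^{|P|+1}\sigma_t$. This does not change $\phi$. In colour $i$, let $(t,\{i\})$ take the place of $t$ in its old link, and link $(t,P)$ with $(t,P\triangle\{i\})$ whenever $P\neq\{i\}$. The new system has the required property.

For each link $\omega$, independently choose a uniformly random edge $y_\omega$ through the vertex of $\omega$. Then $a_{t,i}=y_{\omega(t,i)}-e_t$ lies in $K_i$. For $P\subseteq[k]$ put
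\[ z_{t,P}=e_t+\sum_{i\in P}a_{t,i}. \]
Our gadget consists of the edges $y_\omega$ for singleton links $\omega$, with positive sign, and the edges $z_{t,P}$ with $|P|\geq2$, with sign $(-1)^{|P|+1}\sigma_t$.

We examine its vertices in a part $V_j$. For $\emptyset\neq P\subseteq[k]\setminus\{j\}$, give the vertex
\[ \pi_j(z_{t,P})=\pi_j(z_{t,P\cup\{j\}})=(1-|P|)\pi_j(e_t)+\sum_{i\in P}\pi_j(y_{\omega(t,i)}) \]
the label $\Omega=\{\omega(t,i):i\in P\}$. If $|P|\geq2$ then $\Omega$ determines $t$ and $P$, and if $\Omega=\{\omega\}$ then the vertex is $\pi_j(y_\omega)$. So the label determines the vertex. The following list accounts exactly once for the $j$th vertex of every edge of the gadget.
\begin{itemize}
\item A label with $|P|\geq2$ is used by $z_{t,P}$ and $z_{t,P\cup\{j\}}$.
\item A label $\{\omega\}$, where $\omega=\{t,t'\}$ has colour $i\neq j$, is used by $z_{t,\{i,j\}}$ and $z_{t',\{i,j\}}$.
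\item A label $\{\omega\}$, where $\omega=\{t\}$ has colour $i\neq j$, is used by $y_\omega$ and $z_{t,\{i,j\}}$.
\item A vertex $v\in S\cap V_j$ is used by $y_\omega$, where $\omega$ is the singleton link at $v$.
\end{itemize}
In each of the first three cases the two edges have opposite signs.

Given two distinct labels in $V_j$, condition on all the $y_\omega$ except for one with $\omega$ in their symmetric difference. By \eqref{eq:spread}, the two vertices coincide with probability at most $n^{c-1}$. Similarly, a labelled vertex lies in $E\cup S$ with probability at most $|E\cup S|n^{c-1}=o(1)$. There are $O(1)$ labels, so for some choice the labelled vertices are distinct and avoid $E\cup S$. Let $B$ be the set of labelled vertices. The negative edges form a perfect matching of $B$, and the positive edges form one of $B\cup S$.
\end{proof}

\subsection{Building the absorber}

To pair off repeated vertices economically, we use superconcentrators.

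\begin{thm}[Valiant~\cite{Va}; see also~\cite{Pi}]\label{thm:super}
For every $m\geq1$ there is an acyclic digraph with $O(m)$ nodes and arcs, having $m$ inputs of in-degree zero and $m$ other nodes, the outputs, of out-degree zero, such that any set of inputs can be joined to any equally large set of outputs by node-disjoint paths.
\end{thm}

\begin{lem}[Absorber]\label{lem:absorber}
Let $R\subseteq V$ with $|R|=O(n^{1-\eps})$. There is a small set $B\subseteq V\setminus R$ such that $B\cup S$ has a perfect matching for every divisible $S\subseteq R$.
\end{lem}

\begin{proof}
For a vertex $v$ and a sign $\sigma$, a \emph{copy of $v$ with sign $\sigma$} is a set $Y$ such that $1_Y-\sigma1_v=\partial\phi$ for some $\phi\in\ZZ[X]$ with $|\phi|\leq k$. If $e$ is an edge through $v$, then $e\setminus\{v\}$ is a negative copy of $v$. A union of disjoint negative copies of the $k-1$ vertices of $e\setminus\{v\}$ is a positive copy of $v$. So by \eqref{eq:spread}, every vertex has copies of both signs, of size at most $k^2$, that avoid any given small set. Also, $\{v\}$ itself is a positive copy of $v$.

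Take the list from Lemma~\ref{lem:list}. For each $t\in[M]$ and $v\in e_t$, choose a copy $Y_{t,v}$ of $v$ with sign $\sigma_t$. The \emph{terminals at $v$} are these copies, together with $\{v\}$ if $v\in R$.

If there are $m_v\geq1$ terminals at $v$, take a digraph from Theorem~\ref{thm:super} with $m=m_v$. Assign the positive terminals to distinct inputs and the negative terminals to distinct outputs, and delete the remaining inputs and outputs. Write $z^+$ for the terminal at an input $z$, and $z^-$ for the terminal at an output $z$. For every internal node $z$, choose a positive copy $z^+$ and a negative copy $z^-$ of $v$.

We have chosen $O(M+|R|)$ copies, and $M+|R|\leq n^{1-\eps/2}$ as $c$ is sufficiently small. So we can choose them greedily to be disjoint from each other and from $R$. Let $Z$ be their union, which does not include the terminals $\{v\}$ with $v\in R$. We call the following sets \emph{blocks}:
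\begin{enumerate}
\item $\bigcup_{v\in e_t}Y_{t,v}$, for each $t\in[M]$;
\item $z^+\cup z^-$, for each internal node $z$;
\item $z_1^+\cup z_2^-$, for each arc from $z_1$ to $z_2$.
\end{enumerate}
There are $O(M+|R|)$ blocks, and the indicator of each is $\partial\phi$ for some $\phi$ of size $O(1)$. Apply Lemma~\ref{lem:gadget} to each block $Y$ in turn, obtaining sets $B_Y$ that are disjoint from each other and from $R\cup Z$. Then $B=Z\cup\bigcup_YB_Y$ is small.

Let $S\subseteq R$ be divisible, and take $N$ from Lemma~\ref{lem:list}. We partition $Z\cup S$ into blocks. First use the blocks of type (1) with $t\notin N$. At a vertex $v$, the terminals still to be covered are the $Y_{t,v}$ with $t\in N$, and $\{v\}$ if $v\in S$. By the choice of $N$, equally many of these are positive and negative. Join them by disjoint paths in the digraph at $v$. Use the blocks of type (3) for the arcs of these paths, and those of type (2) for the internal nodes on no path.

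Finally, take a perfect matching of $B_Y\cup Y$ for each block $Y$ in the partition, and one of $B_Y$ for every other block. Together they form a perfect matching of $B\cup S$.
\end{proof}

\section{Almost-perfect matching}\label{sec:match}

For Step 3, let $E$ be a small divisible set and put $V'=V\setminus E$. Then $V'$ is divisible, so it has the same number $n'=n-O(n^{1-\eps/2})$ of vertices in each part. Deleting $E$ disturbs the degrees by more than we can afford, so we first restore exact regularity with weights.

\begin{lem}\label{lem:weights}
There are weights $w(e)=(1+o(1))/D$ on the edges of $\cH[V']$ such that the edges at each vertex of $V'$ have total weight exactly $1$.
\end{lem}

\begin{proof}
Let $\eta=|E|n^{c-1}=o(1)$. By \eqref{eq:spread}, at most $\eta D$ edges at any vertex of $V'$ meet $E$. Let $w_0$ be $1/D$ on the edges of $\cH[V']$ and zero on all other edges.

Given $w_t$ supported on $\cH[V']$, put $f_t=1_{V'}-\partial w_t$. This vector is supported on $V'$, and it lies in $\partial\RR[X]$ because $V'$ is divisible. By Lemma~\ref{lem:average}, $f_t=\partial\psi$ for some $\psi$ with $\|\psi\|_\infty\leq2^k\|f_t\|_\infty/D$. Obtain $w_{t+1}$ by adding to $w_t$ the restriction of $\psi$ to the edges of $\cH[V']$. For $v\in V'$, the value $f_{t+1}(v)$ is the sum of $\psi$ over the edges at $v$ that meet $E$. Hence $\|f_{t+1}\|_\infty\leq2^k\eta\|f_t\|_\infty$.

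Since $\|f_0\|_\infty\leq\eta$, the $w_t$ converge to some $w$ with $\partial w=1_{V'}$ and $\|w-w_0\|_\infty=O(\eta/D)$.
\end{proof}

\begin{lem}\label{lem:greedy}
The hypergraph $\cH[V']$ has at least $((1-o(1))D/\ee^{k-1})^n$ matchings that each leave at most $2kn^{1-\gamma}$ vertices of $V'$ uncovered.
\end{lem}

\begin{proof}
We build a matching in $m=\lfloor(1-n^{-\gamma})n'\rfloor$ steps. At each step we choose an edge that is disjoint from the earlier ones, with probability proportional to its weight $w$. Let $d_v(i)$ be the weight of the edges at $v$ that are still available after $i$ steps. For $i\leq m$ put
\[ p=p_i=1-i/n',\qquad g=g_i=n^{-1/4}p^{-4k},\qquad\theta=g/p^{k-1}. \]
Since $p\geq n^{-\gamma}$, we have $\theta\leq n^{-1/8}$. We claim that with probability $1-o(1)$,
\begin{equation}\label{eq:track}
|d_v(i)-p_i^{k-1}|\leq g_i\qquad\text{for all }i\leq m\text{ and all }v\text{ uncovered after step }i.
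\end{equation}

Define $Y_v^\pm(i)=\pm(d_v(i)-p_i^{k-1})-g_i$. We freeze all these variables once \eqref{eq:track} has failed, and we give $Y_v^\pm$ increment zero at the step that covers $v$ and at all later steps. Initially $Y_v^\pm(0)=-n^{-1/4}$.

Suppose that \eqref{eq:track} holds at time $i<m$ and that $v$ is uncovered. There are $kn'p$ uncovered vertices, so the available edges have total weight $n'p^k(1\pm\theta)$. By \eqref{eq:spread}, the edges through any two given vertices have total weight at most $\kappa=2n^{c-1}$, and $\kappa=o(g)$. Hence, for an available edge $e$ at $v$, the available edges that meet $e$ but avoid $v$ have total weight $(k-1)p^{k-1}(1\pm\theta)+O(\kappa)$. So the expected decrease in $d_v$, counted only when $v$ stays uncovered, is
\[ d_v(i)\cdot\frac{(k-1)p^{k-1}(1\pm\theta)+O(\kappa)}{n'p^k(1\pm\theta)}=(1\pm4\theta)\frac{(k-1)p^{k-2}}{n'}. \]
In the same step, $v$ is covered with probability $O(1/(pn))$, the quantity $p^{k-1}$ decreases by $(k-1)p^{k-2}/n'+O(n^{-2})$, and $g$ increases by $(1+o(1))4kg/(pn')$. As $\theta p^{k-2}=g/p$, the expected increment of $Y_v^\pm$ is at most
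\[ \bigl(4(k-1)-4k+o(1)\bigr)\frac{g}{pn'}+O\Bigl(\frac1{pn^2}\Bigr)\leq0. \]
Thus each $Y_v^\pm$ is a supermartingale. Its increments are $O(\kappa)$, since an edge that avoids $v$ decreases $d_v$ by at most $k\kappa$. By Azuma's inequality, $Y_v^\pm(i)>0$ with probability at most $\exp(-\Omega(n^{1/2-2c}))$. A union bound over $v$, $i$ and the two signs proves the claim.

Any one sequence of $m$ edges satisfying \eqref{eq:track} occurs with probability at most $\prod_{i<m}(1+o(1))/(Dn'p_i^k)$. So the number of matchings of size $m$ is at least
\[ \frac1{2\,m!}\prod_{i<m}(1-o(1))Dn'p_i^k\geq\frac12\bigl((1-o(1))D\bigr)^m\ee^{-(k-1)n}. \]
Here we used $\prod_{i<m}n'p_i\geq m!$ and $\prod_{i<m}p_i\geq n'!/(n')^{n'}\geq\ee^{-n}$. Finally, $m=n-O(n^{1-\eps/2})$ and $D\leq n^k$, so $D^m=((1-o(1))D)^n$.
\end{proof}

\section{Cover down}\label{sec:cover}

Step 4 needs a suitable choice of $R$. A \emph{star at $v$} is a set of edges through $v$ that are disjoint apart from $v$.

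\begin{lem}[Reserve]\label{lem:reserve}
There is a divisible set $R$ of size $O(n^{1-\eps})$ such that every $v\in V$ has a star of at least $n^{1-\gamma/2}$ edges $e$ with $e\setminus\{v\}\subseteq R$.
\end{lem}

\begin{proof}
By \eqref{eq:spread}, we can greedily find a star of at least $n^{1-c}/k$ edges at each vertex. Put each vertex into a set $R_0$ independently with probability $n^{-\eps}$. By Chernoff's bound, with probability $1-o(1)$ we have $|R_0|\leq2kn^{1-\eps}$, and every one of these stars has at least
\[ n^{1-c-(k-1)\eps}/(2k)\geq n^{1-\gamma/2} \]
edges whose other vertices all lie in $R_0$. Using \eqref{eq:spread} again, greedily cover $R_0$ by a matching of at most $|R_0|$ edges. Let $R$ be its vertex set.
\end{proof}

For the upper bound we quote the following entropy estimate.

\begin{thm}[Luria~\cite{Lu}]\label{thm:luria}
Fix $k$. Suppose that a $k$-uniform hypergraph on $kn$ vertices is $D$-regular, with $D\to\infty$, and that every two vertices lie in $o(D)$ edges. Then it has at most $((1+o(1))D/\ee^{k-1})^n$ perfect matchings.
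\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
The upper bound follows from Theorem~\ref{thm:luria} and \eqref{eq:spread}.

For the lower bound, take $R$ from Lemma~\ref{lem:reserve} and then $B$ from Lemma~\ref{lem:absorber}. The case $S=\emptyset$ shows that $B$ has a perfect matching, so $E=R\cup B$ is small and divisible. Consider any matching given by Lemma~\ref{lem:greedy}. Cover the remaining vertices of $V'$ one at a time, by edges of their stars in $R$. At most $2k^2n^{1-\gamma}<n^{1-\gamma/2}$ vertices of $R$ are used, and each of them blocks at most one edge of any star, so this succeeds.

The uncovered set is now $B\cup S$ for some $S\subseteq R$. Since $V$, $B$ and the covered set are divisible, so is $S$. Hence $B\cup S$ has a perfect matching, and we obtain a perfect matching of $\cH$. Every added edge meets $E$, so different starting matchings give different perfect matchings.
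\end{proof}

\section{From subgroups to linear forms}\label{sec:forms}

Only Step 5 is left. Until the proof of Theorem~\ref{thm:main}, we assume that the $L_i$ are primitive. Taking products of solutions shows that the $L$-matchable groups and the $L$-divisible groups are each closed under direct products.

\subsection{Sylow subgroups}

\begin{lem}\label{lem:galois}
If $q$ is a power of a prime $p$ and $p^r>k$, then $\ZZ_q^r$ is $L$-matchable.
\end{lem}

\begin{proof}
Identify $\ZZ_q^r$ with the ring $\mathcal{O}=\ZZ_q[t]/(h)$, where $h$ is monic of degree $r$ and irreducible modulo $p$. This is a local ring with residue field $\FF_{p^r}$. As $k<p^r$, the $k$ hyperplanes $L_i=0$ do not cover $\FF_{p^r}^d$. So there is $b\in\mathcal{O}^d$ such that every $L_i(b)$ is a unit. Take $T=\{sb:s\in\mathcal{O}\}$.
\end{proof}

\begin{lem}[High rank gives divisibility]\label{lem:rank}
There is $r_0\geq k$, depending only on $L$, such that every finite abelian $p$-group of rank at least $r_0$ is $L$-divisible.
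\end{lem}

\begin{proof}
Fix $b_0\in\ZZ^d$ with all $L_i(b_0)\neq0$, and fix $s\geq0$ such that no $L_i(b_0)$ is divisible by the $(s+1)$th power of a prime. Put $r_0=k(sd+1)$. Let $G=Z_1\times\cdots\times Z_r$, where $r\geq r_0$ and the $Z_l$ are non-trivial cyclic $p$-groups.

Each $L_i$ induces a ring homomorphism $\ZZ[G^d]\to\ZZ[G]$. Say that $F\in\ZZ[G]$ is \emph{realised} if there is one $\phi$ that every $L_i$ maps to $F$. The realised elements form a subring containing $\ZZ$. Writing $u_l=\sum_{t\in Z_l}x^t$, we must show that
\begin{equation}\label{eq:expand}
\prod_lu_l=\sum_{P\subseteq[r]}F_P\prod_{l\notin P}|Z_l|,\qquad\text{where }F_P=\prod_{l\in P}(u_l-|Z_l|),
\end{equation}
is realised. We show this for each term of the sum.

First let $|P|<k$. For a generator $g$ of $Z_l$, consider
\[ \psi=\sum_{t\in Z_l}\ \sum_{y\in\{0,\ldots,p^s-1\}^d}x^{tb_0+gy}. \]
The element $L_i(b_0)t$ is equidistributed on a subgroup containing $p^sZ_l$, and $L_i(y)$ is equidistributed modulo $p^s$. So every $L_i$ maps $\psi$ to $p^{sd}u_l$. It follows that $p^{sd|P|}F_P$ is realised. Since $r-|P|\geq ksd$, so is the corresponding term of \eqref{eq:expand}.

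Now let $|P|\geq k$. Divide the forms into classes, putting two forms in the same class if they are proportional modulo $p$. Fix a class $\mathcal{C}$. If $L_j\notin\mathcal{C}$, then some $b\in\ZZ^d$ has $L_j(b)=0$ and $p\nmid L_i(b)$ for all $L_i\in\mathcal{C}$. Indeed, as $L_j$ is primitive, its integer kernel maps onto its kernel modulo $p$. We can therefore choose vectors $b_l$ for $l\in P$ such that no form in $\mathcal{C}$ vanishes modulo $p$ at any $b_l$, while every form outside $\mathcal{C}$ vanishes exactly at some $b_l$. Then
\[ \phi_{\mathcal{C}}=\prod_{l\in P}\Bigl(\sum_{t\in Z_l}x^{tb_l}-|Z_l|\Bigr) \]
is mapped to $F_P$ by the forms in $\mathcal{C}$, and to zero by all other forms. So $\sum_{\mathcal{C}}\phi_{\mathcal{C}}$ realises $F_P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sylow}]
Suppose that $G$ is $L$-divisible, and let $G_p$ be a Sylow subgroup. Projecting a signed solution to $G_p^d$ gives an integer function with sum $|G|/|G_p|$ on every fibre of every $L_i$. The constant function $1$ has sum $|G_p|^{d-1}$ on every fibre. These two numbers are coprime, so $G_p$ is $L$-divisible.

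Conversely, $G_p$ is always $L$-divisible if $p>k$, by Lemma~\ref{lem:galois} applied to its cyclic factors. The same holds if its rank is at least $r_0$, by Lemma~\ref{lem:rank}. Taking the product over $p$ completes the proof.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Matchable groups are clearly divisible. Let $G$ be $L$-divisible and of large exponent. Every $L_i$ maps onto $G$, so it is a primitive form multiplied by a non-zero integer coprime to $|G|$. Removing these multipliers affects neither property of $G$, and nor does deleting a form that equals another up to sign. So we may assume that the forms are primitive and pairwise linearly independent. We may also assume $k\geq2$, as one primitive form is trivial. There is then a positive integer $\Delta$ such that for all $i\neq j$, some $b\in\ZZ^d$ has $L_j(b)=0$ and $L_i(b)=\Delta$.

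Write $G=\prod_q\ZZ_q^{r_q}$, where $q$ runs over prime powers. Let $r_q'=r_q$ if $r_q<2r_0$, and $r_q'=r_0$ otherwise. Then $G=G'\times G''$, where $G'=\prod_q\ZZ_q^{r'_q}$ and every multiplicity in $G''$ is zero or at least $r_0\geq k$. By Lemma~\ref{lem:galois}, $G''$ is $L$-matchable.

Each Sylow subgroup of $G'$ either equals that of $G$ or has rank at least $r_0$. So $G'$ is $L$-divisible, by Proposition~\ref{prop:sylow}. It has the same exponent as $G$, so $n=|G'|$ is large. If $t$ different powers of one prime occur as orders of cyclic factors of $G'$, then $2^{t(t+1)/2}\leq n$. Hence $G'$ has rank $O(\sqrt{\log n})$, and $|G':\Delta G'|=n^{o(1)}$.

Let $X=(G')^d$ and let $K_i$ be the kernel of $L_i$ on $X$. For $i\neq j$,
\[ |X:K_i+K_j|=|G':L_i(K_j)|\leq|G':\Delta G'|\leq n^c. \]
By Theorem~\ref{thm:sub}, $G'$ is $L$-matchable, and hence so is $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:matrix}]
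Let $X$ be the group of solutions in $G^k$, and let $K_i$ be the kernel of the $i$th coordinate on $X$. If there is a solution with integer weights, then every coordinate is surjective, so $K_i$ has index $|G|$. By non-degeneracy there is a positive integer $\Delta$, depending only on $A$, such that for all $i\neq j$ some integer solution has $j$th coordinate $0$ and $i$th coordinate $\Delta$. Then $|X:K_i+K_j|\leq|G:\Delta G|\leq\Delta^r$, and Theorem~\ref{thm:sub} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:queens}]
Put $L_i(y)=\det(v_i,y)$, so that $Q(n)$ counts the common transversals of the kernels $K_i\leq\ZZ_n^2$. Suppose that for each prime $p\mid n$ some direction of $\FF_p^2$ is not represented. By the Chinese remainder theorem there is $b$ such that every $L_i(b)$ is a unit modulo $n$, and the multiples of $b$ form a solution. Since $|\ZZ_n^2:K_i+K_j|\leq|\det(v_i,v_j)|$, Theorem~\ref{thm:sub} gives the count.

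Otherwise we extend P\'olya's argument. Say $v_1,\ldots,v_{p+1}$ represent all directions modulo $p$, and $p^a$ is the exact power of $p$ dividing $n$. Binary forms of degree $p-1$ form a space of dimension $p$. So $\sum_{i\leq p+1}\lambda_iL_i^{p-1}=0$ for some integers $\lambda_i$ that are not all divisible by $p$. Let $\lambda=\sum_i\lambda_i$. Evaluating the identity at $v_j$ gives $\lambda_j\equiv\lambda\pmod p$ for every $j$, so $p\nmid\lambda$. Summing the identity over a solution would give
\[ 0\equiv\lambda\,\frac{n}{p^a}\sum_{t=0}^{p^a-1}t^{p-1}\pmod{p^a}. \]
This is impossible, as the last sum is congruent to $-p^{a-1}$ modulo $p^a$.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

We finish with the cases that our results do not cover.
\begin{itemize}
\item Divisibility does not suffice for all groups of large order. Put $y_0=0$, and let $L$ consist of $y_1,y_2,y_3$ and the six forms $4(y_i-y_j)+3y_1$ with $0\leq i<j\leq3$. Modulo $3$, these are the differences $y_i-y_j$ up to sign. Give a point of $\ZZ_3^3$ weight $3$, $-2$, $1$ or $0$, according as the values in $(y_0,\ldots,y_3)$ have multiplicities $(4)$, $(2,2)$, $(2,1,1)$ or $(3,1)$. Each difference takes the value $0$ with total weight $3-4+2=1$, and each other value with total weight $-4+5=1$. So $\ZZ_3$ is $L$-divisible. The diagonal is a solution for $\ZZ_2^r$, and hence $G=\ZZ_3\times\ZZ_2^r$ is $L$-divisible for every $r$.

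However, $G$ is not $L$-matchable. The six forms all equal $y_1$ on $\ZZ_2^r$, so the three points of a solution at which $y_1\in\ZZ_3\times\{0\}$ would give a solution for $\ZZ_3$. But by the pigeonhole principle, any two points of $\ZZ_3^3$ agree in some difference $y_i-y_j$.

\item For primitive forms, the groups of exponent less than $C$ are described by a finite table. By Lemma~\ref{lem:galois}, matchability is preserved when a multiplicity $r_q$ is increased by at least $k$. The corresponding order on multiplicity vectors is a well-quasi-order, as in Dickson's lemma. So for some $r_1$, the answer depends only on the numbers $\min(r_q,r_1)$. This argument does not compute the table.

\item If a matrix has an invariant factor greater than $1$, Theorem~\ref{thm:main} still applies to groups of order coprime to its non-zero invariant factors. For other groups we have only what follows from Theorem~\ref{thm:sub}, such as Corollary~\ref{cor:matrix}.

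\item The index condition in Theorem~\ref{thm:sub} excludes problems such as toroidal queens in higher dimensions, studied recently in~\cite{HLS}. We expect that a much weaker condition is enough.
\end{itemize}

\begin{conj}
The conclusion of Theorem~\ref{thm:sub} holds for every fixed $c<1$.
\end{conj}

\end{document}
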